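\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Tr{\operatorname{Tr}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\cA{\mathcal A}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Algebraic decay for reflection positive spin chains at zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Coleman's principle predicts that the ground state of a quantum spin chain does not break a continuous symmetry, apart from exceptional cases such as ferromagnets. For antiferromagnets the absence of long-range order has been known since the early nineties, but the arguments do not give the expected power-law decay of correlations.

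We prove such a power law, uniformly in the temperature and the volume, for a class of reflection positive chains. For the Heisenberg antiferromagnet with arbitrary spin $S$, the correlation at distance $r$ is at most a constant times $r^{-1/(\pi\sqrt{S(S+1)})}$. The result also applies to spin ladders, and to the $O(n)$ chains whose loop representation has fewer crosses than bars. For these loops we obtain a polynomial bound on the tail of the length. Finally, we prove algebraic decay for almost every planar vertex model which has a conserved flux and is generated by reflections.
\end{abstract}

\section{Introduction and outline of results}

\subsection{Background and motivation}

The antiferromagnetic Heisenberg chain is defined as follows. At each site of the ring $\Z_L=\Z/L\Z$, with $L\ge4$ even, there is a quantum spin $\mathbf S_x$ of magnitude $S\in\{\frac12,1,\frac32,\dots\}$. The Hamiltonian is
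\begin{equation}\label{heis}
H=\sum_x\mathbf S_x\cdot\mathbf S_{x+1}.
\end{equation}
For this and the other Hamiltonians below we write
\[
\langle Y\rangle=\Tr(Ye^{-\beta H})/\Tr e^{-\beta H}.
\]
Ground states are obtained by letting $\beta\to\infty$, so we are interested in bounds that do not depend on $\beta$ and $L$.

A second family consists of the $O(n)$ chains, $n\ge2$. Here each site carries a copy of $\C^n$, and
\begin{equation}\label{on}
H=-\sum_x\big(aP_{x,x+1}+bQ_{x,x+1}\big),
\end{equation}
where $P$ exchanges the two factors of $\C^n\otimes\C^n$ and $Q=\sum_{i,j}|ii\rangle\langle jj|$. For $n=3$, $a=J_1$ and $b=J_2-J_1$ this is, up to an additive constant, the spin-1 bilinear-biquadratic chain
\begin{equation}\label{blbq}
H=-\sum_x\big(J_1\,\mathbf S_x\cdot\mathbf S_{x+1}+J_2\,(\mathbf S_x\cdot\mathbf S_{x+1})^2\big).
\end{equation}

For $a=u$ and $b=1-u$, with $u\in[0,1]$, the chain \eqref{on} can be described by a dependent percolation model \cite{To,AN,Ue}. On each edge of $\Z_L$, times a circle of length $\beta$, place \emph{crosses} and \emph{bars} according to independent Poisson processes with rates $u$ and $1-u$. A trajectory moves in the time direction and jumps over each cross or bar that it meets. It keeps its direction at a cross and reverses it at a bar. This partitions $\Z_L\times(\R/\beta\Z)$ into loops. The \emph{loop measure} $\P$ is the Poisson measure reweighted by $n^{\#\text{loops}}$.

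At positive temperature, decay of correlations for such systems is well understood. McBryan and Spencer \cite{McS} introduced complex rotations to prove algebraic decay for classical spins in the plane. Koma and Tasaki \cite{KT} extended this to quantum systems in one and two dimensions (see also \cite{BFU}). Their rates are of order $1/\beta$ for large $\beta$, and give no information on ground states.

A ground state of a chain behaves in many respects like a two-dimensional classical system. By analogy with Coleman's theorem \cite{Co}, one therefore expects a power-law bound at zero temperature as well. Some hypothesis is needed: ferromagnets are ordered, and there are even ordered chains whose order parameter is not conserved \cite{WKL}. Pitaevskii and Stringari \cite{PS} used an uncertainty relation to exclude order when a certain susceptibility is finite. Shastry \cite{Sh} combined this with Gaussian domination to prove that \eqref{heis} has no N\'eel order, and Momoi \cite{Mo} gave a general formulation for infinite-volume ground states. These arguments rest on a logarithmic divergence and do not produce a power law.

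More is known in special cases. These include exactly solvable chains, the dimerized chains \eqref{on} with $a=0$ and $n\ge3$ \cite{ADW}, and chains with large $n$ \cite{BMNU,BR}. However, as far as we know, no power-law bound was available for \eqref{heis} with general $S$, or for \eqref{on} with general $n$ and $a\ne0$. For half-integer $S$ algebraic decay is the predicted behaviour \cite{Ha}, so only the exponent in such a bound should admit improvement.

\subsection{Outline of results}

We work with the following class of chains. Each site carries a copy of $\C^D$. For a $D\times D$ matrix $A$, let $A_x$ be the operator which acts on site $x$ as $A$ if $x$ is even, and as the entrywise complex conjugate $\bar A$ if $x$ is odd. Let $K,N,T^1,\dots,T^J$ be Hermitian matrices, let $\kappa>0$, and put
\begin{equation}\label{ham}
H=\sum_xK_x-\sum_xX_{x,x+1},\qquad
X_{x,x+1}=\kappa N_xN_{x+1}+\sum_{j=1}^JT^j_xT^j_{x+1}.
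\end{equation}
We assume that the charge $q_x=(-1)^xN_x$ is conserved, in the sense that
\begin{equation}\label{sym}
[K,N]=0,\qquad [X_{0,1},\,q_0+q_1]=0 .
\end{equation}
Fix $\rho>0$ with $\|[q_0,[q_0,X_{0,1}]]\|\le\rho$. We say that an operator $A$ on site $x$ \emph{has charge} $m$ if $[q_x,A]=mA$.

\begin{thm}\label{main}
Let $H$ satisfy \eqref{ham} and \eqref{sym}, and let $m\ne0$. There is a constant $C$, independent of $L$ and $\beta$, with the following property. If $A$ and $B$ act on two sites at distance $r\ge1$, and $A$ has charge $m$, then
\[
|\langle AB\rangle|\le C\,\|A\|\,\|B\|\,r^{-\eta},\qquad
\eta=\frac{m^2}{\pi}\sqrt{\frac\kappa\rho}.
\]
\end{thm}

\begin{cor}\label{corheis}
For the Heisenberg antiferromagnet \eqref{heis} with any spin $S$, and all $\beta$, $L$ and $1\le r\le L/2$,
\[
|\langle\mathbf S_0\cdot\mathbf S_r\rangle|\le C_S\,r^{-1/(\pi\sqrt{S(S+1)})}.
\]
\end{cor}

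In the next statement $|\gamma|$ is the length of a loop $\gamma$, measured in the time direction, and $\gamma_0$ is the loop through $(0,0)$.

\begin{thm}\label{thmon}
(a) Let $n\ge3$, $a+b\ge0$ and $a<b$. In the chain \eqref{on}, the correlation of any two traceless one-site observables decays algebraically, uniformly in $L$ and $\beta$. In particular this holds for the spin and the nematic correlations of \eqref{blbq} when $J_2\ge0$ and $2J_1<J_2$.

(b) Let $n\ge2$ be an integer, $0\le u<1/2$ and $\eta=\pi^{-1}\sqrt{2(1-2u)/n}$. There is a $C=C(n,u)$ such that, for all $\beta$, $L$, $1\le r\le L/2$ and $1\le\ell\le(L/8)^2$,
\[
\P\big((r,0)\in\gamma_0\big)\le Cr^{-\eta},\qquad
\P(|\gamma_0|\ge\ell)\le C\ell^{-\eta/4}.
\]
Hence no limit of these measures as $L,\beta\to\infty$ has an infinite loop.
\end{thm}

The absence of infinite loops is expected for all $u<1$. We do not settle the range $1/2\le u<1$; see Remark \ref{remfinal}.

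The proof uses a complex rotation whose angle depends on imaginary time as well as on position. The spatial variation of the angle is handled as in \cite{McS,KT}. Its variation in time creates an inhomogeneous magnetic field, and Gaussian domination shows that this field also has only a quadratic cost.

Section 2 contains the trace inequalities that we need. In Section 3 we estimate the cost of a rotation. Section 4 treats classical vertex models, where a similar argument gives algebraic decay for almost every choice of weights (Theorem \ref{thmvertex}). In Section 5 we prove Theorem \ref{main}, Corollary \ref{corheis} with its extension to ladders, and Theorem \ref{thmon}.

Constants denoted by $C$ may change from line to line. They may depend on the interaction and on $m$, but never on the volume, the temperature, the distances involved or the field $h$ introduced below.

\section{Basic properties}

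For a matrix $G$ we write $\re G=(G+G^*)/2$ and $\im G=(G-G^*)/2i$. We denote the operator norm by $\|G\|$, and the Schatten norms by $\|G\|_p=(\Tr(G^*G)^{p/2})^{1/p}$. These norms are decreasing in $p$, are unchanged under multiplication by a unitary, and satisfy H\"older's inequality
\begin{equation}\label{holder}
\|G_1\cdots G_M\|_1\le\prod_{k=1}^M\|G_k\|_M .
\end{equation}

\begin{lem}\label{lemU}
Let $G(t)$, $0\le t\le\beta$, be a piecewise continuous matrix function, and let $U$ solve $\dot U=GU$ with $U(0)=1$. Then
\[
\log\|U(\beta)\|_1\le\frac1\beta\int_0^\beta\log\Tr e^{\beta\re G(t)}\,dt .
\]
\end{lem}

\begin{proof}
Let $\delta=\beta/M$. As $M\to\infty$, the time-ordered product of the matrices $e^{\delta\re G(k\delta)}e^{i\delta\im G(k\delta)}$, $1\le k\le M$, converges to $U(\beta)$. The second factor is unitary, so the $k$-th matrix has $M$-norm $(\Tr e^{\beta\re G(k\delta)})^{1/M}$. Now apply \eqref{holder} and let $M\to\infty$.
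\end{proof}

The next lemma is the Gaussian domination bound of Dyson, Lieb and Simon \cite{DLS}, in the setting of \cite{FILS}. We include the short proof, since we need the exact constant.

\begin{lem}\label{lemGD}
Let $H$ be of the form \eqref{ham}, not necessarily satisfying \eqref{sym}. For all real numbers $v_x$, $x\in\Z_L$,
\[
\Tr\exp\Big(-\beta H+\beta\sum_xv_x(q_x+q_{x+1})\Big)\le
\exp\Big(\frac\beta{2\kappa}\sum_xv_x^2\Big)\Tr e^{-\beta H}.
\]
\end{lem}

\begin{proof}
For $g\in\R^{\Z_L}$ let $Z(g)=\Tr e^{-\beta H(g)}$, where
\[
H(g)=\sum_x(K_x-\kappa N_x^2)-\sum_{x,j}T^j_xT^j_{x+1}
+\frac\kappa2\sum_x(N_x-N_{x+1}-g_x)^2 .
\]
We have $q_x+q_{x+1}=(-1)^x(N_x-N_{x+1})$. So, for $g_x=(-1)^xv_x/\kappa$,
\[
H(g)=H-\sum_xv_x(q_x+q_{x+1})+\frac1{2\kappa}\sum_xv_x^2 ,
\]
and we have to show that $Z(g)\le Z(0)$.

For two lists of matrices $\mathbf B=(B_0,\dots,B_k)$ and $\mathbf D=(D_0,\dots,D_k)$, put
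\[
z(\mathbf B,\mathbf D)=\Tr\exp\Big(B_0\otimes1+1\otimes\bar D_0+\sum_{i=1}^kB_i\otimes\bar D_i\Big).
\]
Then
\begin{equation}\label{cs}
|z(\mathbf B,\mathbf D)|^2\le z(\mathbf B,\mathbf B)\,z(\mathbf D,\mathbf D).
\end{equation}
Indeed, $z(\mathbf B,\mathbf D)$ is the limit of the trace of the $M$-th power of
\[
e^{B_0/M}\otimes e^{\bar D_0/M}+M^{-1}\sum_{i=1}^kB_i\otimes\bar D_i .
\]
Expanding the power gives an expression $\sum_\omega t_\omega(\mathbf B)\overline{t_\omega(\mathbf D)}$, to which the Cauchy--Schwarz inequality applies.

Cut the ring at two opposite bonds, and identify the two halves by reflection. The reflection exchanges even and odd sites. Hence $Z(g)=z(\mathbf B,\mathbf D)$, where $B_0$ and $D_0$ collect the terms acting within one half. A cut bond $(x,x+1)$ contributes the products
\[
\sqrt\beta\,T^j_x\cdot\sqrt\beta\,T^j_{x+1}\qquad\text{and}\qquad
\sqrt{\beta\kappa}\,(N_x-g_x)\cdot\sqrt{\beta\kappa}\,N_{x+1},
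\]
while the squares $(N_x-g_x)^2$ and $N_{x+1}^2$ are assigned to their own halves. Now \eqref{cs} reads $Z(g)^2\le Z(g^+)Z(g^-)$. Here $g^\pm$ agrees with $g$ inside one of the halves, equals minus the mirror image of these values inside the other half, and vanishes on the two cut bonds.

Consider the finite set of vectors with entries in $\{0\}\cup\{\pm g_x:x\in\Z_L\}$. Among the maximizers of $Z$ on this set, choose one, say $\hat g$, with the largest number of zeros. Suppose that $\hat g\neq0$, and cut at a bond where it does not vanish. Then $\hat g^+$ and $\hat g^-$ are both maximizers, and one of them has more zeros than $\hat g$. This is a contradiction, so $\hat g=0$ and $Z(g)\le Z(0)$.
\end{proof}

We also need some estimates for a logarithmic profile. For $R\ge1$ and $c>0$ define, on $\R^2$,
\begin{equation}\label{phi}
\phi(x,t)=\Big(\log\frac{R}{\max(1,\sqrt{x^2+c^2t^2})}\Big)_+ .
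\end{equation}
We write $\nabla\phi(x,t)=\phi(x+1,t)-\phi(x,t)$, and use a dot for the derivative in $t$.

\begin{lem}\label{lemphi}
We have $|\nabla\phi|\le1$. Moreover, with sums over $x\in\Z$ and integrals over $t\in\R$,
\begin{align*}
\sum\int(\nabla\phi)^2&\le\frac\pi c\log R, &
\sum\int\dot\phi^2&\le\pi c\log R+6c,\\
\sum\int(\nabla\phi)^4&\le\frac\pi c, &
\sum\int(e^\phi-1)&\le\frac{20R^2}c .
\end{align*}
\end{lem}

\begin{proof}
Clearly $|\partial_x\phi|\le1$. By Jensen's inequality, $\sum\int(\nabla\phi)^k\le\iint(\partial_x\phi)^k$ for $k=2,4$. Polar coordinates in $(x,ct)$ now give the two bounds on the left.

For $x\ne0$,
\[
\int\dot\phi(x,t)^2\,dt\le\int\frac{c^4t^2}{(x^2+c^2t^2)^2}\,dt=\frac{\pi c}{2|x|}.
\]
The term $x=0$ is at most $2c$, and the terms with $|x|>R$ vanish. Summation gives the bound for $\dot\phi$.

Finally, $e^\phi-1$ vanishes unless $|x|\le R$ and $c|t|\le R$, and it is at most $R\,(\max(1,|x|)\,c|t|)^{-1/2}$. So the last expression is at most $R\cdot5\sqrt R\cdot4\sqrt R/c$.
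\end{proof}

\section{Time-dependent complex rotations}

In this section $H$ satisfies \eqref{ham} and \eqref{sym}, and $m>0$. For the application to loops we include a symmetry-breaking field. Fix a matrix $V$ with $[N,V]=mV$ and $\|V\|\le1$, and put
\[
O=V+V^*,\qquad H^h=H-h\sum_xO_x\qquad(h\ge0).
\]
Let $\langle\cdot\rangle_h$ be the corresponding Gibbs state. Note that $H^h$ is again of the form \eqref{ham}, so Lemma \ref{lemGD} applies to it.

\begin{prop}\label{proprot}
Let $w:\Z_L\times(\R/\beta\Z)\to\R$ be continuous and piecewise $C^1$ in time. Put
\[
f(x,t)=w(x-1,t)+w(x,t),\qquad F(t)=\sum_xf(x,t)\,q_x ,
\]
and suppose that $|\nabla f|\le\lambda$. Then every operator $Y$ satisfies
\[
|\langle Y\rangle_h|\le\big\|e^{F(0)}Ye^{-F(0)}\big\|\,e^{\cA(w)},
\]
where
\[
\cA(w)=\sum_x\int_0^\beta\Big[\frac{\dot w^2}{2\kappa}+\frac\rho2(\nabla f)^2
+C_\lambda(\nabla f)^4+2h\big(\cosh(mf)-1\big)\Big]dt
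\]
and $C_\lambda$ depends only on $\lambda$ and the interaction.
\end{prop}

\begin{proof}
Let $U(t)=e^{F(t)}e^{-tH^h}e^{-F(0)}$. Since $F(\beta)=F(0)$,
\begin{equation}\label{trY}
\big|\Tr(Ye^{-\beta H^h})\big|=\big|\Tr\big(e^{F(0)}Ye^{-F(0)}U(\beta)\big)\big|
\le\big\|e^{F(0)}Ye^{-F(0)}\big\|\,\|U(\beta)\|_1 .
\end{equation}
The operators $F(t)$ commute with each other, so $\dot U=GU$ with
\[
G=\dot F-e^{F}H^he^{-F},\qquad \dot F=\sum_x\dot w(x,t)\,(q_x+q_{x+1}).
\]

We bound $\re G$ term by term. The operators $K_x$ commute with $F$. By \eqref{sym}, $X=X_{x,x+1}$ commutes with $q_x+q_{x+1}$. Therefore $e^FXe^{-F}=e^{sq_x}Xe^{-sq_x}$, where $s=-\nabla f(x,t)$. Taking the adjoint replaces $s$ by $-s$, so the Hermitian part contains only even powers of $s$:
\begin{align*}
\re\big(e^FXe^{-F}\big)&=X+\frac{s^2}2[q_x,[q_x,X]]
+\sum_{k\ge2}\frac{s^{2k}}{(2k)!}(\operatorname{ad}q_x)^{2k}X\\
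&\le X+\frac\rho2s^2+C_\lambda s^4 .
\end{align*}
Here we used that the norm of the double commutator is the same for all bonds. This holds because $[q_x,[q_x,X]]=[q_{x+1},[q_{x+1},X]]$, and an odd bond is the mirror image of an even one.

Next, $V_x$ and $V_x^*$ have charges $m$ and $-m$, in an order that depends on the parity of $x$. Hence
\[
\re\big(e^FO_xe^{-F}\big)=\cosh(mf(x,t))\,O_x\le O_x+2\big(\cosh(mf(x,t))-1\big).
\]
Together these estimates give
\begin{align*}
\re G\le{}&-H^h+\sum_x\dot w(x,t)(q_x+q_{x+1})\\
&+\sum_x\Big[\frac\rho2(\nabla f)^2+C_\lambda(\nabla f)^4+2h\big(\cosh(mf)-1\big)\Big].
\end{align*}
The map $B\mapsto\Tr e^B$ is increasing on Hermitian matrices. We may therefore apply Lemma \ref{lemGD} at each time $t$, with $v_x=\dot w(x,t)$. By Lemma \ref{lemU} we get $\|U(\beta)\|_1\le e^{\cA(w)}\Tr e^{-\beta H^h}$. In view of \eqref{trY}, this completes the proof.
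\end{proof}

We now choose the rotation. Put
\[
\sigma=\pi\sqrt{\rho/\kappa},
\]
so that $\eta=m^2/\sigma$. Let $R\ge1$ and $L\ge8R$, and take $c=2\sqrt{\rho\kappa}$ in \eqref{phi}. For $\lambda>0$ define
\[
w_\lambda(x,t)=-\tfrac\lambda2\,\phi(x,t),\qquad |x|\le L/2,\quad|t|\le\beta/2 .
\]
Since $\phi$ is even in $t$, this is a continuous function on $\Z_L\times(\R/\beta\Z)$, whatever the value of $\beta$.

\begin{lem}\label{lemcost}
The function $f$ associated with $w_\lambda$ satisfies $f(0,0)=-\lambda\log R$ and $|\nabla f|\le\lambda$. If $h=0$ or $m\lambda\le1$, then
\[
\cA(w_\lambda)\le\tfrac12\sigma\lambda^2\log R+C+ChR^2,
\]
where $C$ may depend on $\lambda$.
\end{lem}

\begin{proof}
We have $f(x,t)=-\frac\lambda2(\phi(x-1,t)+\phi(x,t))$ and $\phi(-1,0)=\phi(0,0)=\log R$. This gives the first two statements. By convexity, $\sum_x(\nabla f)^k\le\lambda^k\sum_x(\nabla\phi)^k$ for $k=2,4$. Similarly, if $m\lambda\le1$ then $\sum_x(\cosh(mf)-1)\le\sum_x(e^\phi-1)$. Extending the time integrals to $\R$ and using Lemma \ref{lemphi}, we find
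\[
\cA(w_\lambda)\le\lambda^2\Big(\frac{\pi c}{8\kappa}+\frac{\pi\rho}{2c}\Big)\log R+C+ChR^2 .
\]
Each of the two fractions equals $\sigma/4$.
\end{proof}

As a first consequence, the response to the field is bounded by a power of $h$.

\begin{prop}\label{propfield}
For $0<h\le1$, $L\ge8h^{-1/2}$ and all $\beta$ and $x$,
\[
|\langle O_x\rangle_h|\le Ch^{\min(\eta,1)/4}.
\]
\end{prop}

\begin{proof}
Let $Y$ be the one of $V_x$, $V_x^*$ that has charge $m$. Then $|\langle O_x\rangle_h|\le2|\langle Y\rangle_h|$. Take $R=h^{-1/2}$ and $\lambda=\min(m/\sigma,1/m)$. Proposition \ref{proprot}, applied with $w_\lambda$ translated to $x$, and Lemma \ref{lemcost} give
\[
|\langle Y\rangle_h|\le CR^{-m\lambda+\sigma\lambda^2/2}\le CR^{-m\lambda/2}.
\]
It remains to note that $m\lambda=\min(\eta,1)$.
\end{proof}

\section{An analog for vertex models}

Many discrete planar models have a conserved flux but no known representation by continuous spins with positive weights, so that the method of \cite{McS} does not apply directly. For dimers and related models, a Mermin--Wagner theorem was proved by Taggi and Wu \cite{TW}. Here we consider general weights. No Gaussian domination is available for them, but convexity provides a substitute outside a null set. This section is not needed for the proofs in Section 5.

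\subsection{The model}

Let $\mathcal S$ be a finite set and $q:\mathcal S\to\Z$. Divide the torus $(\R/L\Z)^2$, with $L$ even, into unit cells, each labelled by its lower left corner $z=(x,y)$. A configuration assigns an element of $\mathcal S$ to each side. For a given cell, let $s_1$ and $s_3$ be the states of its vertical sides with even and odd abscissa respectively. Let $s_2$ and $s_4$ be the states of its horizontal sides with even and odd ordinate. Thus the labellings of adjacent cells are mirror images of each other.

A \emph{weight of charge $m$} is a nonzero function $W:\mathcal S^4\to[0,\infty)$ which vanishes unless
\[
d(s):=q(s_3)+q(s_4)-q(s_1)-q(s_2)=m .
\]
Given a weight $W_z$ for each cell, let $Z((W_z))$ be the sum of $\prod_zW_z(s(z))$ over all configurations. Let $Z_L(W)$ be its value when all weights equal $W$. Note that $Z_L(W)\ge(\max W)^{L^2}>0$, because all cells may have the same quadruple $s$.

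Fix a weight $W$ of charge $0$, and weights $W^+$ and $W^-$ of charges $m$ and $-m$, with $m>0$. For $v\in\Z^2\setminus\{0\}$, place $W^+$ at the cell $0$, $W^-$ at the cell $2v$, and $W$ at all other cells. The \emph{charged correlation} $G_L(v)$ is the resulting partition function divided by $Z_L(W)$. We say that $W$ has \emph{algebraic decay} if, for all such $W^\pm$, there are $C,\alpha>0$ with
\[
\limsup_{L\to\infty}G_L(v)\le C|v|^{-\alpha}\qquad\text{for all }v\ne0 .
\]
Finally, for $\xi\in\R^2$ put $W^\xi(s)=W(s)\,e^{\xi_1q(s_1)+\xi_2q(s_2)}$.

\begin{thm}\label{thmvertex}
Let $W$ be any weight of charge $0$. Then $W^\xi$ has algebraic decay for Lebesgue-almost every $\xi\in\R^2$.
\end{thm}

By Fubini's theorem, it follows that almost every weight of charge $0$ has algebraic decay.

\begin{rem}
The word `almost' cannot be omitted. Take $\mathcal S=\{0,1\}$ and $q(s)=s$, and let $W$ be the indicator of $\{s_1=s_3,\,s_2=s_4\}$. Let $W^\pm$ be the indicator of $\{s_3-s_1=\pm1,\,s_2=s_4\}$. Then $G_L(v)=1/2$ for all $v\ne0$ on the horizontal axis and all large $L$. On the other hand, the theorem does not tell whether any particular weight is exceptional.
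\end{rem}

\subsection{Proof of Theorem \ref{thmvertex}}

We use the chessboard estimate \cite{FILS}
\begin{equation}\label{chess}
Z((W_z))\le\prod_zZ_L(W_z)^{1/L^2}.
\end{equation}
To see it here, let $M_x$ be the transfer matrix of column $x$, from its even side to its odd side. Then
\[
Z((W_z))=\Tr(M_0M_1^*M_2\cdots M_{L-1}^*)\le\prod_x\|M_x\|_L ,
\]
and $\|M_x\|_L^L$ is the partition function in which every column has the weights of column $x$. Repeating the argument for rows gives \eqref{chess}.

Since Schatten norms are decreasing, the same representation, used first for columns and then for rows, shows that $L^{-2}\log Z_L(W)$ is decreasing along even $L$. So
\[
p(\xi)=\lim_{L\to\infty}L^{-2}\log Z_L(W^\xi)
\]
exists. It is finite, convex and Lipschitz. By Alexandrov's theorem \cite[Section 6.4]{EG}, a convex function on $\R^2$ has a second-order Taylor expansion at almost every point. Fix such a point. After replacing $W$ by the corresponding tilted weight, we may assume that it is the origin. There are then $\zeta\in\R^2$ and $C<\infty$ with
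\begin{equation}\label{alex}
p(\xi)-p(0)\le\zeta\cdot\xi+C|\xi|^2\qquad\text{for all }\xi\in\R^2 .
\end{equation}
(Away from the origin this follows from the Lipschitz property.)

Group the cells into blocks $\{2i,2i+1\}\times\{2j,2j+1\}$. Let $f$ be a function on cells which is constant on each block, and put $\varepsilon_z=(-1)^{x+y}$. For $k=1,2$ let $z^{(k)}$ be the cell that shares the side $s_k$ with $z$, and put
\[
\xi_k(z)=\tfrac12\,\varepsilon_z\big(f(z^{(k)})-f(z)\big).
\]
Adjacent cells have opposite signs $\varepsilon$, and the sides $s_3$ and $s_4$ are interior to blocks. Collecting the two contributions of each side, we obtain
\begin{equation}\label{parts}
\sum_z\varepsilon_zf(z)\,d(s(z))=\sum_z\big[\xi_1(z)\,q(s_1(z))+\xi_2(z)\,q(s_2(z))\big].
\end{equation}
Moreover, within a block $\xi_1$ takes opposite values on the two cells of a column, and $\xi_2$ takes opposite values on the two cells of a row. Hence
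\begin{equation}\label{zerosum}
\sum_z\xi(z)=0 .
\end{equation}

Now let $f=\lambda\phi(i,j)$ on the block $(i,j)$, where $0<\lambda\le1$ and $\phi$ is given by \eqref{phi} with $c=1$ and $R=|v|$. The vectors $\xi(z)$ are uniformly bounded, and for large $L$ they vanish outside a finite set that does not depend on $L$. The increments of $\phi$ at $(i,j)$ are at most $C/(1+|i|+|j|)$, so
\[
\sum_z|\xi(z)|^2\le C\lambda^2\log R+C .
\]

On every configuration that contributes to the numerator of $G_L(v)$, the left side of \eqref{parts} equals $m(f(0)-f(2v))=m\lambda\log R$. Therefore $R^{m\lambda}G_L(v)Z_L(W)$ is the partition function in which the weight of each cell $z$ is tilted by $\xi(z)$. Apply \eqref{chess} to it. The two special cells contribute a bounded factor, so
\[
\limsup_{L\to\infty}G_L(v)\le CR^{-m\lambda}\exp\sum_z\big(p(\xi(z))-p(0)\big)
\le CR^{-m\lambda+C\lambda^2},
\]
where we used \eqref{alex} and \eqref{zerosum}. The constants do not depend on $\lambda$, and the exponent is negative for small $\lambda$. \qed

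\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By taking adjoints if necessary, we may assume that $m>0$. Let $A$ and $B$ act on the sites $x$ and $y$. The Gibbs state is invariant under $\exp(i\theta\sum_zq_z)$, so
\[
\langle AB\rangle=\big\langle A\;e^{im\theta}e^{i\theta q_y}Be^{-i\theta q_y}\big\rangle
\qquad\text{for all }\theta\in\R .
\]
Average this over $\theta\in[0,\Theta]$ and let $\Theta\to\infty$. This replaces $B$ by its component of charge $-m$, whose norm is at most $\|B\|$. So we may assume that $B$ has charge $-m$. We may also assume that $r\ge8$.

Take $h=0$, $R=r/4$ and $\lambda=m/\sigma$. Since $L\ge2r=8R$, we can define
\[
w(z,t)=w_\lambda(z-x,t)-w_\lambda(z-y,t).
\]
The two terms contribute to $\cA(w)$ only at sites within distance $R+1$ of $x$ and $y$ respectively, and these two sets are disjoint. Hence, by Lemma \ref{lemcost},
\[
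\cA(w)=2\cA(w_\lambda)\le\sigma\lambda^2\log R+C .
\]
Further, $f(x,0)=-\lambda\log R$ and $f(y,0)=\lambda\log R$, so that
\[
e^{F(0)}ABe^{-F(0)}=R^{-2m\lambda}AB .
\]
Proposition \ref{proprot} now gives
\[
|\langle AB\rangle|\le C\|A\|\|B\|\,R^{-2m\lambda+\sigma\lambda^2}
=C\|A\|\|B\|\,(r/4)^{-m^2/\sigma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{corheis}]
In the standard basis, $\Gamma=e^{i\pi S^2}$ satisfies $\Gamma\bar S^j\Gamma^{-1}=-S^j$ for the three components $j=1,2,3$. Take $K=0$, $\kappa=1$, $N=S^3$, $T^1=S^1$ and $T^2=S^2$ in \eqref{ham}. Conjugation by $\Gamma$ on the odd sites turns this Hamiltonian into \eqref{heis}, and turns each $q_x$ into the third spin component at $x$. In particular \eqref{sym} holds.

Up to sign, the double commutator becomes $S^1\otimes S^1+S^2\otimes S^2$. For a Hermitian matrix $T$ we have $\pm2\,T\otimes T\le(T\cdot T)\otimes1+1\otimes(T\cdot T)$. So we may take $\rho=S(S+1)$. By rotation invariance, $\langle\mathbf S_0\cdot\mathbf S_r\rangle$ is $\frac32$ times the real part of the correlation between the raising operator at $0$ and the lowering operator at $r$. The raising operator has charge $1$, and Theorem \ref{main} applies.
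\end{proof}

\begin{rem}
The same argument applies to a ladder made of $k$ copies of \eqref{heis}, with the same real Heisenberg couplings, of arbitrary sign, inside every rung. Regard a rung as one site, let $K$ be its internal Hamiltonian, and let $N=\sum_{i=1}^kS^3_{(i)}$. An orthogonal change of basis in the index $i$ writes $\sum_iS^3_{(i)}\otimes\bar S^3_{(i)}$ as $k^{-1}N\otimes\bar N$ plus terms of the form $T\otimes\bar T$. So we may take $\kappa=1/k$ and $\rho=kS(S+1)$, and the exponent is $1/(\pi k\sqrt{S(S+1)})$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thmon}]
Let $E_{jk}$ be the matrix units, and let $N=i(E_{21}-E_{12})$ be the generator of rotations in the first coordinate plane. Choose a basis $\{T\}$ of the Hermitian matrices which is orthonormal for the trace inner product, consists of real symmetric and imaginary antisymmetric matrices, and contains $N/\sqrt2$. Then $P=\sum_TT\otimes T$ and $Q=\sum_TT\otimes\bar T$. Therefore
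\[
aP+bQ=(a+b)\sum_{T\text{ symmetric}}T\otimes\bar T
+(b-a)\sum_{T\text{ antisymmetric}}T\otimes\bar T .
\]
So, if $a+b\ge0$ and $a<b$, the chain \eqref{on} has the form \eqref{ham} with $\kappa=(b-a)/2$. Since $\bar N=-N$, the charge $q_x$ acts as $N$ at every site, and \eqref{sym} follows from the $O(n)$ invariance of $P$ and $Q$. Since $\|N\|=\|P\|=1$ and $\|Q\|=n$, any $\rho\ge4(|a|+n|b|)$ is admissible. All of this holds equally for the other coordinate planes.

\smallskip
(a) The matrices $E_{jj}-E_{kk}$ and $E_{jk}+E_{kj}$, with $j\ne k$, are sums of matrices of charge $\pm2$ for the plane $(j,k)$. The matrix $E_{jk}-E_{kj}$ is a sum of matrices of charge $\pm1$ for the plane $(k,l)$, where $l\notin\{j,k\}$. These matrices span the traceless ones, so (a) follows from Theorem \ref{main}.

\smallskip
(b) Here $\kappa=(1-2u)/2$, and we take $\rho=4n$. For $m=2$ the exponent in Theorem \ref{main} is then the stated $\eta$, and $\eta<1$. Let $O=E_{11}-E_{22}$. We have $O=V+V^*$, where $V$ has charge $2$ and norm $1$.

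We use two identities from the loop representation \cite{Ue}:
\[
\langle O_0O_r\rangle=\frac2n\,\P\big((r,0)\in\gamma_0\big),\qquad
\frac{\Tr e^{-\beta H^h}}{\Tr e^{-\beta H}}=\E\prod_\gamma\frac{n-2+2\cosh(h|\gamma|)}n .
\]
Both are obtained by expanding the exponential in the operators $P$ and $Q$, and summing over the $n$ basis vectors that a loop can carry. The first identity and Theorem \ref{main} give the first bound in (b).

For the second bound, let $\psi(s)=\log\big((n-2+2\cosh s)/n\big)$. This function is nonnegative and convex, with $\psi(0)=0$ and $\psi(1)>0$. Hence $\psi(s)\ge\psi(1)s$ for $s\ge1$. Take $h=1/\ell$. By Jensen's inequality and the translation invariance of $\P$,
\[
\log\frac{\Tr e^{-\beta H^h}}{\Tr e^{-\beta H}}
\ge\psi(1)\,h\;\E\sum_{\gamma:\,|\gamma|\ge\ell}|\gamma|
=\psi(1)\,h\beta L\;\P(|\gamma_0|\ge\ell).
\]
The left side is a convex function of $h$ which vanishes at $0$. It is therefore at most $h\beta\sum_x\langle O_x\rangle_h$. Since $L\ge8h^{-1/2}$, Proposition \ref{propfield} bounds this by $C\beta L\,h^{1+\eta/4}$. Dividing by $h\beta L$ completes the proof.
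\end{proof}

\begin{rem}\label{remfinal}
For the chains, reflection positivity enters only through Lemma \ref{lemGD}. The proofs work for any chain with nearest-neighbour interactions conserving the charge, provided that it satisfies the inequality of that lemma with some finite constant in place of $1/(2\kappa)$. For the $O(n)$ chains our constant is $1/(1-2u)$. It diverges as $u\uparrow1/2$, and for $u>1/2$ the antisymmetric terms have the wrong sign for reflection positivity. This is why Theorem \ref{thmon} stops at $u=1/2$. No such inequality can hold uniformly in $L$ and $\beta$ at $u=1$, where the chain is a ferromagnet and is ordered. Whether it holds for $1/2\le u<1$ remains open.
\end{rem}

\end{document}
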